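\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}[defn]{Example}
\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{theorem}[defn]{Theorem}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\alph*)}}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Ga}{\mathbb G_a}
\newcommand{\be}{\mathbf e}
\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
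\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cHR}{\mathcal{HR}}
\newcommand{\IH}{\mathrm{IH}}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\id}{\mathrm{id}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\End}{End}

\begin{document}
\title{A Fulton--Lazarsfeld theorem for the Hodge--Riemann relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which polynomials in the Chern classes of ample vector bundles
satisfy the hard Lefschetz theorem and the Hodge--Riemann relations on all
smooth complex projective varieties. The bidegree $(p,q)$ and the ranks are
arbitrary, and no Hodge number is assumed to vanish. The answer is a
signature condition on the intersection cohomology of finitely many Schubert
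varieties. In bidegree $(0,0)$ it is the criterion of Fulton and Lazarsfeld.
The polynomials in question form a semialgebraic set that depends on the
bidegree only through $\min(p,q)$, and they are closed under products. We
also show that, on any flag variety, a class satisfying the Hodge--Riemann
relations on Schubert varieties satisfies them on every subvariety, and on
the cohomology of every polarized pure Hodge module.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $p+q+k$. A class
$\gamma\in H^{k,k}(X,\R)$ defines a Hermitian form
\[\langle\alpha,\beta\rangle_\gamma=\sqrt{-1}^{\,q-p}(-1)^{(p+q)(p+q+1)/2}
\int_X\alpha\wedge\bar\beta\wedge\gamma\]
on $H^{p,q}(X)$. By classical Hodge theory, powers of ample classes have the
following property.

\begin{defn}\label{d.HR}
The class $\gamma$ has the \emph{Hodge--Riemann property in bidegree $(p,q)$}
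if, for every ample class $h\in N^1(X)$ and every $j\ge0$, the form
$\langle-,-\rangle_{\gamma h^{2j}}$ is positive definite on the kernel of
multiplication by $\gamma h^{2j+1}$ on $H^{p-j,q-j}(X)$.
\end{defn}

The property implies the hard Lefschetz theorem and the Lefschetz
decomposition for $\gamma$. The purpose of this paper is to find all
characteristic classes of ample vector bundles that have it.

In bidegree $(0,0)$ this is Griffiths' problem on numerically positive
polynomials. Fulton and Lazarsfeld \cite{FL} showed that these are the
nonzero nonnegative combinations of Schur polynomials. Ross and Toma
\cite{RT} proved the property for Schur classes in bidegree $(1,1)$. They
also showed that it can fail for positive combinations of Schur classes, and
for a single Chern class in bidegree $(2,2)$ \cite[Section~9]{RT}. Lu and
Zheng \cite{LZ} proved it for Schur classes whenever $H^{p-2,q-2}(X)=0$, and
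asked which polynomials have it. Using a theorem of Ross, S\"u\ss, and
Wannerer \cite{RSW}, they answered this for line bundles in bidegree $(1,1)$.

To state the general answer, fix positive integers $\be=(e_1,\dots,e_r)$ and
$k$. Let $\cS^k_\be$ be the space of real homogeneous polynomials of degree
$k$ in $r$ groups of $e_1,\dots,e_r$ variables that are symmetric in each
group. Let $c$ be the sum of all the variables. For $g\in\cS^k_\be$ and
$\epsilon\in\R$, let $g_\epsilon$ be obtained from $g$ by adding $\epsilon c$
to each variable. By an \emph{ample tuple} on $X$ we mean a tuple
$E=(E_1,\dots,E_r)$ of ample $\R$-twisted vector bundles of ranks
$e_1,\dots,e_r$. We write $g(E)$ for the value of $g$ at the Chern roots.

For $\nu\gg0$, consider the product over $1\le a\le r$ of the Grassmannians
of rank $e_a$ quotients of $\C^\nu$, with universal quotient bundles
$Q=(Q_1,\dots,Q_r)$. A Schubert variety $X_u$ of dimension $k+2j$ in this
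product gives a symmetric bilinear form on intersection cohomology,
\[B_u(g)(y,y')=\int_{X_u}y\,y'\,g(Q),\qquad y,y'\in\IH^{2j}(X_u,\R).\]
For each $j$ there are finitely many such forms, and they do not depend on
$\nu$. They can be computed on Zelevinskii's small resolutions \cite{Ze},
which are iterated Grassmannian bundles.

\begin{defn}
Let $\cU^k_\be(m)$ be the open set of $g\in\cS^k_\be$ such that $B_u(g)$ is
nondegenerate, with the same signature as $B_u(c^k)$, for all $X_u$ of
dimension $k,k+2,\dots,k+2m$. Let $\cHR^k_\be(m)$ be the set of nonzero
elements of the closure of $\cU^k_\be(m)$.
\end{defn}

\begin{theorem}\label{t.main}
Let $p,q\ge0$ and $m=\min(p,q)$. For $g\in\cS^k_\be$, the following are
equivalent.
\begin{enumerate}
\item For every smooth projective variety $X$ of dimension $p+q+k$ and every
ample tuple $E$ on $X$, the class $g(E)$ has the Hodge--Riemann property in
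bidegree $(p,q)$.
\item $g\in\cHR^k_\be(m)$.
\item $g_\epsilon\in\cU^k_\be(m)$ for all but finitely many $\epsilon>0$.
\end{enumerate}
\end{theorem}

In particular, condition (a) is semialgebraic, is decidable when $g$ has
rational coefficients, and depends on $(p,q)$ only through $\min(p,q)$.

\begin{remark}\leavevmode
\begin{enumerate}
\item For $\dim X_u=k$, the numbers $B_u(g)$ are the Schur coefficients of
$g$. Thus $m=0$ gives the criterion of \cite[Theorem~I]{FL}.
\item For $\be=(1,\dots,1)$ the $X_u$ are products of projective spaces. In
this case $\cHR^k_\be(1)$ is the set of nonzero dually Lorentzian
polynomials, by \cite[Theorem~1.7]{LZ}. Taking the closure of a signature
condition follows the definition of Lorentzian polynomials in \cite{BH}.
\item Larson and Stapledon \cite{LS} proved a Hodge--Riemann inequality in
all degrees for a single Schur class, with a modified notion of primitivity.
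Li and Zheng \cite{LiZ} and Li \cite{Li} treat products of Schur and Schubert
classes of nef bundles. These papers cover K\"ahler manifolds and abstract
Lefschetz modules, whereas we stay in the projective setting. They concern
particular families of classes and do not give a criterion for a general $g$.
\end{enumerate}
\end{remark}

Vanishing of Hodge numbers has the effect of lowering $m$.

\begin{theorem}\label{t.vanish}
Let $0\le m\le\min(p,q)$, and assume that $p\ne q$ or $p=q=m$. Then
$g\in\cHR^k_\be(m)$ if and only if condition \textup{(a)} of
Theorem~\ref{t.main} holds for all $X$ with $H^{p-m-1,q-m-1}(X)=0$.
\end{theorem}

In the excluded case no such $X$ exists. The sets of Hodge--Riemann
polynomials in \cite[Definition~6.1]{LZ} with $\min(p,q)\ge1$ correspond to
$m=1$, so all of them coincide, apart from the vacuous cases $p=q\ge2$. For
example, \cite[Theorem~1.1]{LZ} follows from its case $p=q=1$.

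\begin{theorem}\label{t.product}
We have $\cHR^{k'}_\be(m)\cdot\cHR^{k''}_\be(m)\subseteq\cHR^{k'+k''}_\be(m)$.
\end{theorem}

The two factors may involve the same bundles or different ones. For $m=1$,
this removes the extra hypothesis from the result on multiplication by
derived Schur polynomials in \cite[Section~6.4]{LZ}.

For one bundle of rank two the criterion is a form of total positivity.
Compare the results of Macias Marques, McDaniel, and Seceleanu \cite{MMS} on
Gorenstein algebras of codimension two.

\begin{cor}\label{c.two}
Let $g\in\cS^k_2$ and write $(1-z)g(z,1)=\sum_{i\in\Z}\beta_iz^i$. Then
$g\in\cU^k_2(m)$ if and only if
\[\det(\beta_{s+i-i'})_{0\le i,i'\le j}>0\qquad
\text{for all integers }0\le s\le k/2,\ 0\le j\le m.\]
In particular, $c_1^2-tc_2\in\cHR^2_2(m)$ if and only if
$t\le4\sin^2\frac{\pi}{4\lfloor m/2\rfloor+6}$.
\end{cor}

The bound is $1$ in bidegrees $(0,0)$ and $(1,1)$, and $(3-\sqrt5)/2$ in
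bidegree $(2,2)$.

Behind these results is a reduction to Schubert varieties that holds in every
Lie type.

\begin{theorem}\label{t.flag}
Let $F$ be a flag variety of a connected reductive group, $L\in N^1(F)$ an
ample class, and $\gamma\in H^{2k}(F,\R)$ with $k\ge1$. Assume that, for
every Schubert variety $X_u$ of dimension $k+2j\le d$, the form
$\int_{X_u}yy'\gamma$ on $\IH^{2j}(X_u,\R)$ is nondegenerate and has the same
signature as $\int_{X_u}yy'L^k$. Then $\gamma$ is Hodge--Riemann with respect
to $L$ on the cohomology of every polarized pure Hodge module on $F$ whose
support has dimension at most $d$. In particular, this holds on $\IH^*(X)$
for every variety $X$ of dimension at most $d$ that is finite over $F$.
\end{theorem}

The conclusion means that the classes $\gamma L^l$, $l\ge0$, satisfy the hard
Lefschetz theorem and the Hodge--Riemann relations; see
Definition~\ref{d.module} and Section~\ref{s.nearby}.

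A cycle on $F$ degenerates, under a unipotent group, to a union of Schubert
varieties \cite{Hi,FMSS}. We degenerate Hodge modules in the same way, using
Saito's nearby cycles \cite{S1,S2}. The weight spectral sequence gives a
complex, and we apply the theorem of Saito and of Guill\'en and Navarro Aznar
\cite{GN} on polarized complexes to its quotient by the kernel of $\gamma$.
This resembles the pointwise-to-global argument of Dinh and Nguy\^en
\cite{DN}, with Schubert varieties in place of points. Polarized complexes
serve a similar purpose in the tropical Hodge theory of Amini and Piquerez
\cite{AP}.

An ample bundle need not define a map to a Grassmannian. To prove
Theorem~\ref{t.main}, we therefore use the degeneration of the diagonal of
$F\times F$ studied by Brion \cite{Br}. We then substitute the Chern classes
of $E$ in the second factor of the resulting complex. The substitution uses
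the class of the diagonal, as in \cite{Li}. The main point is that enough of
the exactness of the complex survives it (Lemma~\ref{l.exact}).

Section~\ref{s.linear} contains the linear algebra. In Section~\ref{s.flag}
we prove Theorem~\ref{t.flag} and construct the complex attached to the
diagonal. In Section~\ref{s.ample} we specialize this complex to ample
bundles. The remaining statements are proved in Section~\ref{s.poly}.

\subsection*{Convention}
Varieties are irreducible and defined over $\C$. Cohomology has complex
coefficients unless indicated otherwise. The signature of a form is the
number of its positive eigenvalues minus the number of its negative ones.

\section{Hermitian modules and complexes}\label{s.linear}

In this section, we give a criterion for the Hodge--Riemann relations to pass
from a complex to its cohomology (Proposition~\ref{p.transfer}). We then
recall a positivity property of top Chern classes.

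\subsection{Definitions and first properties}

A \emph{Hermitian module of formal dimension $n$} is a finite-dimensional
graded complex vector space $M=\bigoplus_{i\in\Z}M^i$ with a nondegenerate
Hermitian form such that $(M^i,M^j)=0$ for $i+j\ne n$. The \emph{centered
degree} of $M^i$ is $2i-n$. We call $M$ \emph{effective} if $M^i=0$ for
$i<0$. If $\gamma$ is a self-adjoint operator of degree $k$, then
$M_\gamma=M/\ker\gamma$, with the form $(x,\gamma y)$, is a Hermitian module
of formal dimension $n-k$.

\begin{defn}\label{d.module}
Let $L$ and $\gamma$ be commuting self-adjoint operators of degrees $1$ and
$k$. We say that $\gamma$ is \emph{Hodge--Riemann on $(M,L)$} if, whenever
$l=n-k-2i\ge0$,
\[(-1)^i(x,\gamma L^lx)>0\quad
\text{for all nonzero $x\in M^i$ with $\gamma L^{l+1}x=0$.}\]
We say that $L$ \emph{polarizes} $M$ if the identity is Hodge--Riemann on
$(M,L)$.
\end{defn}

A Hermitian form on $M^i$ is called \emph{standard} if it is nondegenerate of
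signature $\sum_{j\le i}(-1)^j(\dim M^j-\dim M^{j-1})$.

\begin{lemma}\label{l.signature}
The following are equivalent.
\begin{enumerate}
\item $\gamma$ is Hodge--Riemann on $(M,L)$.
\item $\gamma$ is injective in centered degrees $\le-k$, and $L$ polarizes
$M_\gamma$.
\item Whenever $l=n-k-2i\ge0$, the form $(x,\gamma L^ly)$ on $M^i$ is
standard.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (a) makes $\gamma L^l$ injective on $M^i$. If $\gamma$ is injective
in centered degrees $\le-k$, then $M$ and $M_\gamma$ agree there, and the
inequalities in (a) and (b) are the same. Thus (a) and (b) are equivalent.
Under either (a) or (c), the forms in (c) are nondegenerate. Then
$L\colon M^{i-1}\to M^i$ is an isometric embedding whose orthogonal
complement is $\ker\gamma L^{l+1}$. This complement is definite of sign
$(-1)^i$ exactly when the two signatures differ by
$(-1)^i(\dim M^i-\dim M^{i-1})$.
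\end{proof}

\begin{example}\label{e.column}
Let $X$ be smooth and projective, and let $a,b\in\Z$. The spaces
$M^i=H^{a+i,b+i}(X)$, with the form
$\sqrt{-1}^{\,b-a}(-1)^{(a+b)(a+b+1)/2}\int_X\alpha\wedge\bar\beta$, make a
Hermitian module of formal dimension $\dim X-a-b$. We call it a \emph{column}
of $H^*(X)$. Every ample class polarizes it. If $a-b=p-q$, then
Definition~\ref{d.HR} says that $\gamma$ is Hodge--Riemann on $(M,h)$ for all
ample $h\in N^1(X)$.
\end{example}

\subsection{A criterion for complexes}

A \emph{Hermitian complex of formal dimension $n$} is a finite-dimensional
bigraded complex vector space $K=\bigoplus K^{i,w}$ with the following data:
\begin{itemize}
\item a nondegenerate Hermitian form that pairs $K^{i,w}$ only with
$K^{n-i,-w}$;
\item commuting self-adjoint operators $L$, $N$, $\partial$ of bidegrees
$(1,0)$, $(-1,-2)$, $(0,-1)$, with $\partial^2=0$.
\end{itemize}
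We call $w$ the \emph{weight} and $2i-w-n$ the \emph{centered degree}. Thus
$\partial$ raises the centered degree by one. We say that $K$ is
\emph{polarized} if the following hold for all $l,w\ge0$. The operator $L^l$
is a bijection from centered degree $-l$ to centered degree $l$, the operator
$N^w$ is a bijection from weight $w$ to weight $-w$, and
\begin{equation}\label{e.pol}
(-1)^i(x,L^lN^wx)>0
\end{equation}
for all nonzero $x\in K^{i,w}$ of centered degree $-l$ with
$L^{l+1}x=N^{w+1}x=0$.

The bijections make $K$ a representation of
$\mathfrak{sl}_2\times\mathfrak{sl}_2$. Let $\theta$ be the product of the
two Weyl elements, normalized to send each $x$ as above to a positive
multiple of $L^lN^wx$. By the Lefschetz decomposition, \eqref{e.pol} says
that $(-1)^i(x,\theta y)$ is an inner product on every $K^{i,w}$. This
description shows that a tensor product of polarized objects is polarized,
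for the sums of the operators.

\begin{lemma}[{\cite[Section 4.2]{S1}, \cite[Section 4]{GN}}]\label{l.GN}
If $K$ is polarized, so is its cohomology $H(K)$.
\end{lemma}

\begin{proof}
Here is the usual argument. The adjoint of $\partial$ for the inner product
is $\partial^*=\theta^{-1}\partial\theta$. If $\partial\ne0$, it is an
extremal vector of a subrepresentation $\C^2\boxtimes\C^2$ of $\End(K)$,
which contains $\partial^*$. The anticommutator is an equivariant map
\[S^2(\C^2\boxtimes\C^2)=(\C^3\boxtimes\C^3)\oplus\C\to\End(K).\]
It kills the first summand because $\partial^2=0$. Hence
$\partial\partial^*+\partial^*\partial$ is invariant. Its kernel is a
subrepresentation of $K$ that maps isomorphically onto $H(K)$.
\end{proof}

\begin{prop}\label{p.transfer}
Let $K$ be a Hermitian complex of formal dimension $n$, and let $\gamma$ be a
self-adjoint operator of bidegree $(k,0)$ commuting with $L$, $N$,
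$\partial$. Let $M$ be a Hermitian module of formal dimension $n$ with
operators $L,\gamma$ as in Definition~\ref{d.module}. Assume the following.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item The complex $K_\gamma=K/\ker\gamma$, with the form $(x,\gamma y)$, is
polarized.
\item The subcomplex $\ker\gamma$ has no cohomology in centered degrees
$\le-k$.
\item There are maps $\iota\colon M^i\to H(K)^{i,0}$ that commute with $L$
and $\gamma$, satisfy $N\iota=0$, and multiply the form by a positive
constant.
\end{enumerate}
Then $\gamma$ is Hodge--Riemann on $(M,L)$.
\end{prop}

\begin{proof}
We measure centered degrees in $K$. By (B), the map
$\pi\colon H(K)\to H(K_\gamma)$ is injective in centered degrees $\le-k$ and
surjective in centered degrees $<-k$. Let $l=n-k-2i\ge0$ and let
$0\ne\alpha\in M^i$ satisfy $\gamma L^{l+1}\alpha=0$. By (C), $\iota$ is
injective. As $\iota\alpha$ has centered degree $-k-l$, the class
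$x=\pi\iota\alpha$ is nonzero. It satisfies $Nx=0$.

By Lemma~\ref{l.GN}, $H(K_\gamma)$ is polarized. The class $L^{l+1}x$ pairs
only with $H(K_\gamma)^{i-1,0}$, which has centered degree $-k-l-2$. Every
element of this space is of the form $\pi y$, and its pairing with $L^{l+1}x$
is $(y,\iota\gamma L^{l+1}\alpha)=0$. Hence $L^{l+1}x=0$. Now \eqref{e.pol}
for $x$ gives $(-1)^i(\alpha,\gamma L^l\alpha)>0$.
\end{proof}

\subsection{Top Chern classes}

We use the following case of the theory of nilpotent orbits in two variables
\cite[Theorem~3.3]{CK}, \cite[Proposition~4.72]{CKS}, applied to cohomology
as in \cite{Ca}. See also \cite{dCM,AHL}.

\begin{theorem}[Cattani--Kaplan--Schmid]\label{t.CKS}
Let $\xi$ be a nef class and $\eta$ an ample class on a smooth projective
variety $Y$. For every column $H$ of $H^*(Y)$, the class $\eta$ polarizes
$\ker\xi/(\ker\xi\cap\xi H)$, with the form and the grading induced from $H$.
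\end{theorem}

This subquotient is the primitive part of weight zero for the weight
filtration of $\xi$. The next lemma is known: descent along top Chern classes
is used in \cite{Li}, in the framework of \cite{LiZ}. We include a proof.

\begin{lemma}\label{l.top}
Let $\cN$ be a nef vector bundle of rank $f$ on a smooth projective variety
$T$, and let $M$ be a column of $H^*(T)$. Every ample class $\omega$
polarizes $M_{c_f(\cN)}$.
\end{lemma}

\begin{proof}
Let $Y$ be the bundle of rank one quotients of $\cN\oplus\cO$ and let
$\xi=c_1(\cO_Y(1))$. Then $\xi$ is nef and $\xi+\omega$ is ample. Put
$\zeta=\sum_j(-1)^jc_j(\cN)\xi^{f-j}$. The column of $H^*(Y)$ containing $M$
is $H=M[\xi]/\xi\zeta M[\xi]$. We have $\ker\xi=\zeta M$, and the image of
$\zeta\alpha$ in $H/\xi H=M$ is $(-1)^fc_f(\cN)\alpha$. So multiplication by
$\zeta$ identifies $M_{c_f(\cN)}$ with $\ker\xi/(\ker\xi\cap\xi H)$. It
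raises degrees by $f$, and
$(\zeta\alpha,\zeta\beta)=(-1)^f(\alpha,c_f(\cN)\beta)$. The two signs
$(-1)^f$ cancel in Definition~\ref{d.module}, and $\xi+\omega$ acts as
$\omega$. Apply Theorem~\ref{t.CKS}.
\end{proof}

\section{Flag varieties}\label{s.flag}

In this section, we prove Theorem~\ref{t.flag} and attach a polarized complex
to the diagonal of a flag variety (Proposition~\ref{p.diagonal}).

\subsection{Nearby cycles}\label{s.nearby}

Let $F$ be a flag variety of a connected reductive group $G$, with an ample
class $L$. For a polarized pure Hodge module $\cP$ on $F$, the space
$\HH(\cP)=\bigoplus_s\HH^s(F,\cP)$ is a sum of columns, as in
Example~\ref{e.column}. Each column is polarized by $L$
\cite[Th\'eor\`eme~5.3.1]{S1}, and $\HH^s$ has centered degree $s$. A class
$\gamma\in H^{2k}(F,\R)$ acts as a self-adjoint operator of degree $k$. We
call it \emph{Hodge--Riemann on $\HH(\cP)$} if it is so on every column.

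Let $\rho\colon\Gm\to G$ be a morphism of varieties. Let $\widetilde\cP$ be
the image of $\cP\boxtimes\Q^H_{\Gm}[1]$ under the automorphism
$(x,t)\mapsto(\rho(t)x,t)$ of $F\times\Gm$. Let $\psi_\rho\cP$ be its
unipotent nearby cycles at $t=0$, with logarithm of monodromy $N$. The
support of $\psi_\rho\cP$ has dimension at most that of the support of $\cP$.
If $\cP$ has weight $w_0$, put $\cP_w=\mathrm{gr}^W_{w_0+w}\psi_\rho\cP$. We
use the following results of Saito.
\begin{enumerate}[label=(N\arabic*)]
\item For $w\ge0$, $N^w\colon\cP_w\to\cP_{-w}(-w)$ is an isomorphism. The
kernel $\cP_w^\prim$ of $N^{w+1}$ on $\cP_w$ is a pure Hodge module,
polarized by the induced pairing composed with $N^w$
\cite[5.1.6, 5.2.10]{S1}.
\item Let $f$ be a projective morphism with source $F$. Nearby cycles commute
with $f_*$, and the weight spectral sequence from
$\bigoplus_{s,w}\mathcal H^sf_*\cP_w$ to $\mathcal H^*f_*\psi_\rho\cP$
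degenerates at $E_2$ \cite[2.14, 2.15]{S2}.
\item Each column of $E_1=\bigoplus_w\HH(\cP_w)$, with the operators $L$,
$N$, and $\partial=d_1$, is a polarized complex. The identification of $E_2$
with the graded limit cohomology respects the pairings \cite[5.3.4]{S1}.
\end{enumerate}
In the conventions of \cite{GN}, $L$ and $N$ are skew-adjoint for a bilinear
form $S$. Our form is $(-1)^iS(x,C\bar y)$ for $x$ of degree $i$, where $C$
is the Weil operator.

The direct images of $\widetilde\cP$ on $\Gm$ are the constant variations
with fibers $\HH^s(F,\cP)$, and $G$ acts trivially on $H^*(F)$. Therefore
\begin{equation}\label{e.limit}
H(E_1)\simeq\HH(\cP),\quad\text{concentrated in weight }w=0,
\end{equation}
compatibly with the forms and with the action of $H^*(F)$.

For a connected subgroup $H\subseteq G$, a Hodge module is called
\emph{$H$-equivariant} if the pullbacks of its underlying perverse sheaf
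under the action and the projection $H\times F\to F$ are isomorphic. This
property passes to subquotients \cite[4.2.6]{BBD}.

\begin{lemma}\label{l.equiv}\leavevmode
\begin{enumerate}
\item Let $\cP$ be $H$-equivariant and let $H'\subseteq G$ be a connected
subgroup. Let $\phi\colon H'\times\mathbb A^1\to G$ be a morphism with
$\phi(h,0)=h$ and $\rho(t)^{-1}\phi(h,t)\rho(t)\in H$ for $t\ne0$. Then
$\psi_\rho\cP$ is $H'$-equivariant.
\item If $\rho(t)=\mu(1/t)$ for a homomorphism $\mu\colon\Ga\to G$, then
$\psi_\rho\cP$ is $\mu(\Ga)$-equivariant.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The smooth maps $(h,x,t)\mapsto(x,t)$ and $(h,x,t)\mapsto(\phi(h,t)x,t)$
give isomorphic pullbacks of $\widetilde\cP$. Nearby cycles commute with
smooth pullback.

(b) Use instead the map $(h,x,t)\mapsto(\mu(h)x,t/(1+ht))$. The functions $t$
and $t/(1+ht)$ define the same nearby cycles functor on sheaves, because
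$1+ht$ has a logarithm near $t=0$.
\end{proof}

\subsection{Reduction to Schubert varieties}

Let $U$ be a maximal unipotent subgroup of $G$. The Schubert varieties $X_u$
are the closures of its orbits, and we put $|u|=\dim X_u$. Their intersection
cohomology consists of classes of type $(i,i)$. Thus
$I_u=\bigoplus_i\IH^{2i}(X_u)$ is an effective Hermitian module of formal
dimension $|u|$, polarized by $L$. The hypothesis of Theorem~\ref{t.flag}
says that certain forms on the spaces $I_u^j$ are standard.

The orbits of $U$ are affine spaces, so every polarizable variation of Hodge
structure on an orbit is constant. Hence a $U$-equivariant polarized pure
Hodge module is an orthogonal sum
\begin{equation}\label{e.decomp}
\bigoplus_uV_u\otimes\IC(X_u),
\end{equation}
where the $V_u$ are polarized Hodge structures.

\begin{proof}[Proof of Theorem \ref{t.flag}]
We use induction on $d$. The statement is empty for $d<k$. We may assume that
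$L$ is very ample.

We first show that $\gamma$ is Hodge--Riemann on $I_u$ for $|u|\le d$. By
induction we may assume $|u|=d$. We check Lemma~\ref{l.signature}(c). For
$l=0$ this is the hypothesis. For $l\ge1$, let $Y$ be a general hyperplane
section of $X_u$. Since $2i=d-k-l<d-1$, restriction
$\IH^s(X_u)\to\IH^s(Y)$ is bijective for $s\le2i$ \cite[Section~7]{GM}. It
takes the form defined by $\gamma L^l$ to the form defined by
$\gamma L^{l-1}$, which is standard by induction.

Choose a chain $1=U_0\subset\dots\subset U_b=U$ of normal subgroups with
$U_{j+1}=U_j\rtimes\mu_j(\Ga)$. We prove the theorem for $U_j$-equivariant
$\cP$ by descending induction on $j$. The case $j=b$ follows from
\eqref{e.decomp} and the previous paragraph. Let $j<b$, let $\cP$ be
$U_j$-equivariant, and take $\rho(t)=\mu_j(1/t)$. By Lemma~\ref{l.equiv},
with $\phi(h,t)=h$ in part (a), $\psi_\rho\cP$ is $U_{j+1}$-equivariant.
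Hence $\gamma$ is Hodge--Riemann on every $\HH(\cP_w^\prim)$.

Let $K$ be a column of $E_1$. By (N1), $E_1$ is the sum of the spaces
$N^a\HH(\cP_w^\prim)$, $0\le a\le w$. Lemma~\ref{l.signature}(b) now shows
that $K_\gamma$ is polarized and that $\ker\gamma$ vanishes in centered
degrees $\le-k$. We conclude by Proposition~\ref{p.transfer}, with $\iota$
given by \eqref{e.limit}.
\end{proof}

\subsection{The diagonal}

Let $A=H^*(F)$, graded by half the cohomological degree, and let $D=\dim F$.
We write $X^v$ for the opposite Schubert varieties, $|v|$ for the
\emph{codimension} of $X^v$, and $I^v=\bigoplus_i\IH^{2i}(X^v)$.

\begin{prop}\label{p.diagonal}
There is a polarized complex $\cD$ of $A\otimes A$-modules, of formal
dimension $D$ and with Lefschetz operator $L\otimes1+1\otimes L$, with the
following properties.
\begin{enumerate}
\item There is an orthogonal decomposition
$\cD=\bigoplus_{|u|\le|v|}V_{uv}\otimes I_u\otimes I^v$. The operator $N$
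acts on the spaces $V_{uv}$, which are polarized and concentrated in centered
degree $0$.
\item The cohomology $H(\cD)$ has weight $0$ and is isomorphic to $A$ as a
graded $A\otimes A$-module.
\item The spaces $C_u=\bigoplus_vV_{uv}\otimes I^v$ and
$C^v=\bigoplus_uV_{uv}\otimes I_u$ carry $A$-linear differentials
$\partial_u$ and $\partial^v$ of centered degree one. We have
$\partial=\partial'+\partial''$, where
$\partial'=\bigoplus_v\partial^v\otimes\id_{I^v}$ and
$\partial''=\bigoplus_u\id_{I_u}\otimes\partial_u$.
\item The complex $C_u$ is exact if $X_u\ne F$. The complex $C^v$ is exact if
$X^v\ne F$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U^-$ be opposite to $U$. Choose a cocharacter $\lambda=\lambda(t)$ such
that, as $t\to0$, we have $\lambda h\lambda^{-1}\to1$ for $h\in U$ and
$\lambda^{-1}h'\lambda\to1$ for $h'\in U^-$. Apply Section~\ref{s.nearby} to
the constant Hodge module $\cP$ on the diagonal of $F\times F$, with
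$\rho=(1,\lambda)$. Let $\cD$ be the column of $E_1$ formed by the classes of
type $(i,i)$. Then (b) is \eqref{e.limit}.

Lemma~\ref{l.equiv}(a) applies to the diagonal subgroup of $G\times G$ and to
\[\phi((h,h'),t)=(\lambda^{-1}h'\lambda h,\ h'\lambda h\lambda^{-1}).\]
It shows that $\psi_\rho\cP$ is $U\times U^-$-equivariant. By
\eqref{e.decomp}, each $\cP_w$ is a sum of modules
$\IC(X_u)\boxtimes\IC(X^v)$ tensored with Hodge structures. Their supports
have dimension at most $D$, that is, $|u|\le|v|$. Together with (N1), this
gives (a).

The differential is induced by the extension classes $\cP_w\to\cP_{w-1}[1]$.
Perverse sheaves have no negative $\Ext$ groups. By the K\"unneth formula,
$\Ext^1$ between two external products is therefore
$(\Ext^1\otimes\Hom)\oplus(\Hom\otimes\Ext^1)$. A homomorphism between two of
our simple perverse sheaves is zero or a scalar. This gives (c). The Koszul
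signs can be absorbed into $\partial_u$ and $\partial^v$, since each $I_u$
and each $I^v$ lives in centered degrees of a single parity.

Apply (N2) to the first projection $f\colon F\times F\to F$. The direct image
of $\widetilde\cP$ is the constant Hodge module on $F\times\Gm$, so
$f_*\psi_\rho\cP$ is the constant Hodge module on $F$. The complex $C_u$ is a
column of the multiplicity space of $\IC(X_u)$ in the $E_1$-term for $f$.
Degeneration at $E_2$ makes it exact for $X_u\ne F$. The second projection
gives the assertion about $C^v$.
\end{proof}

\section{Ample vector bundles}\label{s.ample}

In this section, we replace the second factor of $\cD$ by the cohomology of a
variety carrying an ample tuple. The result is Proposition~\ref{p.main}.

Fix $n\ge1$ and $\nu\ge2n+\max_ae_a$. From now on $F$ is the product of
Grassmannians of the introduction, with $L=c(Q)$ and universal sequences
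$0\to S_a\to\cO^\nu\to Q_a\to0$. Let $R=\bigoplus_{j\ge0}\cS^j_\be\otimes\C$.
The map $R\to A$, $g\mapsto g(Q)$, is surjective, and it is bijective in
degrees $\le2n$.

By a \emph{Hermitian $R$-module} we mean an effective Hermitian module $M$ of
formal dimension $n_M\le n$, with a graded action of $R$ in which real
polynomials are self-adjoint. The action factors through $A$.

\subsection{Schubert varieties of small codimension}

Let $\Delta\in A\otimes A$ be the class of the diagonal. It is the top Chern
class of $\bigoplus_aS_a^*\boxtimes Q_a$. For a Hermitian $R$-module $M$, put
\[W^v(M)=(I^v\otimes M)_\Delta.\]
This is effective of formal dimension $n_M-|v|$, so it vanishes for
$|v|>n_M$. Since $\Delta$ annihilates all elements $g\otimes1-1\otimes g$,
the two actions of $R$ on $W^v(M)$ agree. More precisely, define
$[y,y']\in A$ for $y,y'\in I^v$ by $\int_F[y,y']g=(gy,y')$ for all $g\in A$.
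Then $W^v(M)$ is the quotient of $I^v\otimes_RM$ by the radical of the form
\[(y\otimes\alpha,y'\otimes\beta)_\Delta=([y,y']\alpha,\beta).\]
For $X^v=F$ we get $W^v(M)=M$.

\begin{defn}\label{d.regular}
We call $M$ \emph{regular} if the form $(x,c^ly)_\Delta$ on
$(I^v\otimes_RM)^i$ is nondegenerate for all $v$ and $i$ with
$l=n_M-|v|-2i\ge0$. We call $M$ \emph{admissible} if, in addition, $c$
polarizes every $W^v(M)$.
\end{defn}

If $M$ is regular, then $I^v\otimes_RM\to W^v(M)$ is bijective in centered
degrees $\le0$.

\begin{lemma}\label{l.free}
For $|v|\le n$, the minimal graded free cover of the $R$-module $I^v$ is
bijective in degrees $\le n$.
\end{lemma}

\begin{proof}
We use the resolution $\widetilde X^v\to X^v$ of Kempf and Laksov \cite{KL}.
In the $a$-th factor, $X^v$ is defined by conditions
$\dim(S_a\cap V_j)\ge j$ for $1\le j\le\ell_a$, where $(V_j)$ is a fixed
flag and $\ell_a\le n$. The resolution chooses a flag of subspaces
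$D_{a,j}\subseteq S_a\cap V_j$ of dimension $j$. The flags
$D_{a,j}\subseteq V_j$ form an iterated projective bundle $\Fl_v$. Over it,
$\widetilde X^v$ is the fiber product of the bundles of rank $e_a$ quotients
of $\C^\nu/D_{a,\ell_a}$. As $\nu-\ell_a-e_a\ge n$, the surjection
$H^*(\Fl_v)\otimes R\to H^*(\widetilde X^v)$ is bijective in degrees $\le n$.
So the assertion holds for $H^*(\widetilde X^v)$. It passes to the direct
summand $I^v$ provided by the decomposition theorem \cite{BBD}.
\end{proof}

\begin{lemma}\label{l.exact}
Let $M$ be regular and let $|u|\le n$. The complex
$C_u(M)=\bigoplus_vV_{uv}\otimes W^v(M)$, with the differential induced by
$\partial_u$, has no cohomology in negative centered degrees.
\end{lemma}

\begin{proof}
By regularity, it suffices to prove this for $C_u\otimes_RM$. Let
$P_\bullet\to M$ be the minimal graded free resolution. It is finite, and
$P_j$ lives in degrees $\ge j$. Give $V_{uv}\otimes(I^v\otimes_RP_j)^i$ the
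total degree $2i+|v|-n_M-j$. Since $D>n$, we have $X_u\ne F$. Thus $C_u$ is
exact, and so is the total complex $C_u\otimes_RP_\bullet$.

Let $Z$ be the kernel of $C_u\otimes_RP_\bullet\to C_u\otimes_RM$. Its
cohomology for the differential of $P_\bullet$ is the sum of the spaces
$V_{uv}\otimes\Tor_j^R(I^v,M)^i$ with $j\ge1$. If such a space is nonzero,
then $i\ge j$, and $i+|v|>n$ by Lemma~\ref{l.free}. Its total degree is thus
positive. Hence $H^s(C_u\otimes_RM)=H^{s+1}(Z)=0$ for $s<0$.
\end{proof}

The next lemma is a form of the local hard Lefschetz theorem for cones
\cite[Section~14]{BL}.

\begin{lemma}\label{l.scalar}
Let $h$ be a self-adjoint operator of degree one on $M$ such that
$h^{n_M-2i}\colon M^i\to M^{n_M-i}$ is bijective for $2i\le n_M$. If $R$ acts
through the map $R\to\C[h]$ that sends every variable to $h$, then $M$ is
regular.
\end{lemma}

\begin{proof}
The module $M$ is an orthogonal sum of modules $\C[h]x$ with $x$ primitive,
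and $c$ acts as a nonzero multiple of $h$. So it is enough to prove the
following statement. For $2i+|v|\le n$, the form on $(I^v\otimes_R\C[h])^i$
induced by $[-,-]$, with values in $\C h^{2i+|v|}$, is nondegenerate.

Let $\PP$ be the space of lines in $\bigoplus_a\Hom(\C^\nu,\C^{e_a})$, with
hyperplane class $h$, and let $\PP^\circ$ be the open set of tuples of
surjections. There is a smooth map $\pi\colon\PP^\circ\to F$ with
$\pi^*Q_a=\cO(1)^{e_a}$. Let $Y$ be the closure of $Y^\circ=\pi^{-1}(X^v)$ in
$\PP$. We claim that the maps
\[(I^v\otimes_R\C[h])^i\longrightarrow\IH^{2i}(Y^\circ)
\longleftarrow\IH^{2i}(Y)\]
are bijective. The complement of $\PP^\circ$ has codimension $>2n$ in $\PP$.
Hence $Y\setminus Y^\circ$ has codimension $>n\ge2i$ in $Y$, which settles
the second map. By the decomposition theorem and base change, the first map
is a direct summand of
\[(H^*(\widetilde X^v)\otimes_R\C[h])^i\longrightarrow
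H^{2i}(\widetilde X^v\times_F\PP^\circ).\]
Here $\widetilde X^v\times_F\PP^\circ$ is the complement of a closed set of
codimension $>n$ in a projective bundle over $\Fl_v$ with fibers of dimension
$\ge n$. So both sides equal $(H^*(\Fl_v)[h])^i$, and the claim follows.

Up to complex conjugation, $[-,-]$ is induced by the duality morphism
$\cI\otimes\cI\to\C_F[2|v|]$, where $\cI$ is the intersection complex of
$X^v$ shifted to begin in degree zero. Its pullback under $\pi$ is the
restriction to $\PP^\circ$ of the corresponding morphism for
$Y\subseteq\PP$. Moreover, $H^{2j}(\PP)=H^{2j}(\PP^\circ)$ for $j\le n$. Our
form is therefore $\int_Yy\bar y'h^{\dim Y-2i}$ on $\IH^{2i}(Y)$. It is
nondegenerate by the hard Lefschetz theorem \cite{BBD}.
\end{proof}

\subsection{Admissibility}

\begin{prop}\label{p.admissible}
Let $E$ be an ample tuple on a smooth projective variety $X$, and let $M$ be
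an effective column of $H^*(X)$ of formal dimension $n$. Let $M_t$ denote $M$
with $R$ acting through the twisted tuple $E\langle t\,c(E)\rangle$. For all
but finitely many $t\in\R$ for which this tuple is ample, all the modules
$W^v(M_t)$, including $M_t$ itself, are admissible.
\end{prop}

\begin{proof}
Let $v,v',i$ satisfy $l=n-|v|-|v'|-2i\ge0$ and $i\ge0$. Choose graded spaces
of minimal generators $G^v\subseteq I^v$ and $G^{v'}\subseteq I^{v'}$. By
Lemma~\ref{l.free}, the space
\[J^i=(G^{v'}\otimes G^v\otimes M)^i\]
maps isomorphically onto $(I^{v'}\otimes_RI^v\otimes_RM)^i$, whatever the
action of $R$ on $M$. Let $\Delta$ and $\Delta'$ denote the diagonal class
acting on $I^v\otimes M$ and on $I^{v'}\otimes M$. Consider the form
\begin{equation}\label{e.double}
(x,\Delta'\Delta c^ly)\qquad(x,y\in J^i).
\end{equation}
The modules $W^v(M)$ are all regular if and only if all these finitely many
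forms are nondegenerate. Indeed, the case $X^{v'}=F$ expresses the regularity
of $M$, and if $M$ is regular then $J^i=(I^{v'}\otimes_RW^v(M))^i$.

For $\tau\in\R$, let $R$ act on $M$ through the substitution
$x\mapsto\tau x+c$ in all variables, followed by evaluation at $E$. The
determinants of the forms \eqref{e.double} are polynomials in $\tau$. For
$\tau=0$, Lemma~\ref{l.scalar} shows that $M$ is regular. Then each $W^v(M)$
again satisfies the hypotheses of that lemma, and so is regular. Thus the
determinants vanish for only finitely many $\tau$. For $\tau\ne0$, rescaling
$M^i$ by $\tau^i$ identifies this $R$-module with $M_{1/\tau}$, and
multiplies the form by a nonzero constant. Hence all $W^v(M_t)$ are regular
for all but finitely many $t$.

Fix such a $t$ for which the twisted tuple is ample, and replace $E$ by this
tuple. By Lemma~\ref{l.signature}, it remains to show that \eqref{e.double}
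has signature $\sum_{j\le i}(-1)^j(\dim J^j-\dim J^{j-1})$. Let $Z^v\to X^v$
and $Z^{v'}\to X^{v'}$ be projective small resolutions \cite{Ze}, so that
$H^*(Z^v)=I^v$ and $H^*(Z^{v'})=I^{v'}$. Then $I^{v'}\otimes I^v\otimes M$ is
a column of the cohomology of $T=Z^{v'}\times Z^v\times X$, and
$\Delta'\Delta$ is the product of the top Chern classes of the nef twisted
bundles
\[\cN_a=\bigl(S_a^*|_{Z^{v'}}\oplus S_a^*|_{Z^v}\bigr)\otimes E_a.\]
Replace the twists of the $E_a$ by nearby rational ones, and replace the nef
class $c(E)$ in \eqref{e.double} by a nearby ample class $\omega$ on $T$. The
forms remain nondegenerate and keep their signatures. In particular, $J^i$ is
the degree $i$ part of $(I^{v'}\otimes I^v\otimes M)_{\Delta'\Delta}$ for the
new data. It suffices to show that $\omega$ polarizes this module.

There is a finite cover of $X$ by a smooth variety on which the twists become
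integral \cite[Lemma~2.1]{BG}, \cite[Proposition~2.67]{KM}. Up to a positive
factor in the form, our module is an orthogonal direct summand of its
analogue on the cover. The latter is polarized by $\omega$, by
Lemma~\ref{l.top} applied to $\bigoplus_a\cN_a$.
\end{proof}

\subsection{Hodge--Riemann relations on admissible modules}

\begin{prop}\label{p.main}
Let $M$ be an admissible Hermitian $R$-module.
\begin{enumerate}
\item If $g\in\cU^k_\be(m)$ and $n_M\le k+2m$, then $g$ is Hodge--Riemann on
$(M,c)$.
\item Let $g'\in\cU^{k'}_\be(m)$, $g''\in\cU^{k''}_\be(m)$, and
$n_M\le k'+k''+2m$. Assume that every $W^v(M)$ is admissible, and that $g'$
is injective on $I_u$ in centered degrees $\le-k'$ for all $|u|\le n$. Then
$g'g''$ is Hodge--Riemann on $(M,c)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Delta$ act on $\cD\otimes M$ through the second copy of $A$ and through
$M$. It commutes with the operators of $\cD$. So
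\[K=(\cD\otimes M)_\Delta=\bigoplus_{|u|\le|v|\le n_M}
V_{uv}\otimes I_u\otimes W^v(M)\]
is a Hermitian complex of formal dimension $n_M$. It is a double complex for
the centered degrees $s'$ of $I_u$ and $s''$ of $W^v(M)$, with differentials
$\partial'$ and $\partial''$.

Let $z\in\cD^{0,0}$ be a cocycle representing $1\in A$, and let $\iota\alpha$
be the class of $z\otimes\alpha$ in $H(K)$. By
Proposition~\ref{p.diagonal}(b), the elements $Nz$ and
$(f\otimes1-1\otimes f)z$, for $f\in A$, are coboundaries. Hence $N\iota=0$,
and $\iota$ is linear for both actions of $R$ on $H(K)$. In particular, it
takes $2c$ to the Lefschetz operator of $K$. For reasons of degree, only the
K\"unneth component $[\mathrm{pt}]\otimes1$ of $\Delta$ contributes to
$(\iota\alpha,\iota\beta)$. Therefore
\[(\iota\alpha,\iota\beta)=\kappa\,(\alpha,\beta),\qquad
\kappa=(z,(1\otimes[\mathrm{pt}])z).\]
We have $\kappa>0$ because $H(\cD)$ is polarized. This gives condition (C) of
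Proposition~\ref{p.transfer} in both cases. We check (A) and (B).

(a) Let $\gamma$ be the action of $g$ on the factors $I_u$. As $|u|\le k+2m$,
Theorem~\ref{t.flag} shows that $g$ is Hodge--Riemann on each of them. Hence
\[K_\gamma=\bigoplus V_{uv}\otimes(I_u)_g\otimes W^v(M)\]
is a sum of tensor products of polarized objects, which gives (A). Moreover,
$\ker\gamma=\bigoplus_u\ker(g|I_u)\otimes C_u(M)$. By
Lemmas~\ref{l.signature}(b) and \ref{l.exact}, its $\partial''$-cohomology
lies in the range $s'>-k$, $s''\ge0$. This gives (B).

(b) Let $g'$ act on $I_u$, let $g''$ act on $W^v(M)$, and let $\gamma$ be the
product of these operators. Then
\[K_\gamma=\bigoplus V_{uv}\otimes(I_u)_{g'}\otimes W^v(M)_{g''}.\]
A nonzero term has $k'\le|u|\le|v|\le n_M-k''\le k'+2m$, so $(I_u)_{g'}$ is
polarized by Theorem~\ref{t.flag}. For any $v$ with $|v|\ge k'$, the module
$W^v(M)$ has formal dimension at most $k''+2m$, so $g''$ is Hodge--Riemann on
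it by (a). This gives (A).

For (B), we keep the centered degrees of $K$ and use the exact sequence
\[0\to\ker(g'|K)\to\ker\gamma\to
\bigoplus_{k'\le|v|\le n_M}(C^v/\ker g')\otimes\ker(g''|W^v(M))\to0.\]
By the argument in (a) and the injectivity hypothesis, the first term has no
cohomology in centered degrees $\le-k'$. In the last term $|v|\ge1$, so $C^v$
is exact. Its subcomplex $\ker g'$ lies in the range $s'>-k'$. Thus the
$\partial'$-cohomology of the last term lies in the range $s'\ge-k'$,
$s''>-k''$. This gives (B).
\end{proof}

\section{Hodge--Riemann polynomials}\label{s.poly}

In this section, we prove Theorems~\ref{t.main}, \ref{t.vanish}, and
\ref{t.product}, and then work out the case of rank two.

\subsection{The classification}

Fix $p,q,m$ as in Theorem~\ref{t.vanish}. Say that $g\in\cS^k_\be$ satisfies
$(*)$ if $g(E)$ has the Hodge--Riemann property in bidegree $(p,q)$ for every
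ample tuple $E$ on every smooth projective $X$ of dimension $p+q+k$ with
$H^{p-m-1,q-m-1}(X)=0$. For $m=\min(p,q)$ this is condition (a) of
Theorem~\ref{t.main}.

\begin{lemma}\label{l.generic}
Assume $g(1,\dots,1)>0$ and fix $u$. For all but finitely many $\epsilon$,
the forms $(x,g_\epsilon c^ly)$ on $I_u^i$, where $l=|u|-k-2i\ge0$, are
nondegenerate.
\end{lemma}

\begin{proof}
Their determinants are polynomials in $\epsilon$. These are nonzero by the
hard Lefschetz theorem, since $\epsilon^{-k}g_\epsilon$ tends to
$g(1,\dots,1)c^k$ as $\epsilon\to\infty$.
\end{proof}

Every element of $\cHR^k_\be(m)$ is a nonzero nonnegative combination of
products of Schur polynomials, so it satisfies the hypothesis of the lemma.

\begin{prop}\label{p.sufficient}
If $g_\epsilon\in\cU^k_\be(m)$ for all small $\epsilon>0$, then $g$ satisfies
$(*)$. So does any product $g=g'g''$ of two polynomials with this property.
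\end{prop}

\begin{proof}
Let $X$ and $E$ be as in $(*)$ and put $M^i=H^{p-m+i,q-m+i}(X)$. This column
has formal dimension $n=k+2m$. It is effective, by the vanishing assumption
and the hard Lefschetz theorem. Let $e=e_1+\dots+e_r$ and put
\[E'=E\Bigl\langle-\frac{\epsilon}{1+e\epsilon}\,c(E)\Bigr\rangle.\]
Then $E=E'\langle\epsilon\,c(E')\rangle$, so $g(E)=g_\epsilon(E')$. The tuple
$E'$ is ample for small $\epsilon>0$. Choose such an $\epsilon$ outside the
finite sets excluded by Proposition~\ref{p.admissible} and, in the case of a
product, by Lemma~\ref{l.generic} for $g'$ and $|u|\le n$.
Proposition~\ref{p.main} shows that $g(E)$ is Hodge--Riemann on $(M,c(E'))$.
In particular, the form $(x,g(E)y)$ on $M^m$ is standard.

Let $h\in N^1(X)$ be ample and let $0\le j\le m$. Let $Y\subseteq X$ be a
smooth complete intersection of $2j$ very ample divisors whose classes are
multiples of $h$. As $k\ge1$, restriction to $Y$ is bijective on cohomology
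in degrees $\le p+q-2j$. Apply the first paragraph to $Y$, with
$(p-j,q-j,m-j)$ in place of $(p,q,m)$. It shows that the form
$(x,g(E)h^{2j}y)$ on $M^{m-j}$ is standard. By Lemma~\ref{l.signature},
$g(E)$ is Hodge--Riemann on $(M,h)$.
\end{proof}

\begin{prop}\label{p.necessary}
If $g$ satisfies $(*)$, then $g_\epsilon\in\cU^k_\be(m)$ for all but finitely
many $\epsilon>0$.
\end{prop}

\begin{proof}
Let $0\le j\le m$. Let $Z$ be a smooth projective variety of dimension $k+2j$
whose cohomology consists of classes of type $(i,i)$, and let $E$ be an ample
tuple on $Z$. We claim that $g(E)$ has the Hodge--Riemann property in
bidegree $(j,j)$. To change the bidegree we take a product with a
hypersurface, as in \cite[Section~3]{LZ}.

Let $\Sigma$ be a smooth hypersurface of dimension $p+q-2j$ and of large
degree, or a point if $p+q=2j$. It carries a nonzero primitive class $\sigma$
of type $(p-j,q-j)$. By the K\"unneth formula and the assumption on $p,q,m$,
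we have $H^{p-m-1,q-m-1}(Z\times\Sigma)=0$. Apply $(*)$ to the tuple
$E\boxtimes\cO_\Sigma(1)$ and to the classes $\alpha\otimes\sigma$, where
$\alpha\in H^{i,i}(Z)$ and $i\le j$. The hyperplane class of $\Sigma$ kills
$\sigma$, and $\langle\sigma,\sigma\rangle_1>0$. The claim follows.

Taking $Z=\PP^k$ and $E_a=\cO(1)^{e_a}$, we get $g(1,\dots,1)>0$. Next let
$Z$ be a projective small resolution of a Schubert variety $X_u$ of dimension
$k+2j$. For $\epsilon>0$, the tuple $Q\langle\epsilon\,c(Q)\rangle$ is nef on
$Z$, so it becomes ample after an arbitrarily small twist. By the claim,
$B_u(g_\epsilon)$ is a limit of standard forms. It is therefore standard
whenever it is nondegenerate. We conclude by Lemma~\ref{l.generic}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{t.vanish}]
By Propositions~\ref{p.sufficient} and \ref{p.necessary}, $(*)$ is equivalent
to condition (c) of Theorem~\ref{t.main}. Clearly (c) implies (b).

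For the converse, first let $f\in\cU^k_\be(m)$. Since this set is open,
Proposition~\ref{p.sufficient} applies to $f$, so $f$ satisfies (c). Hence
$f_\epsilon$ lies in the closure of $\cU^k_\be(m)$ for every $\epsilon>0$. By
continuity, the same is true of $g_\epsilon$ for every $g\in\cHR^k_\be(m)$.
So the forms $B_u(g_\epsilon)$ in the definition of $\cU^k_\be(m)$ are limits
of standard forms, and Lemma~\ref{l.generic} gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.product}]
By Theorem~\ref{t.main}, both factors satisfy the hypothesis of
Proposition~\ref{p.sufficient}. So their product satisfies $(*)$ for $p=q=m$.
Apply Theorem~\ref{t.main} again.
\end{proof}

\subsection{Rank two}

\begin{proof}[Proof of Corollary \ref{c.two}]
Regard $Q^*$ as a plane $\Lambda$. The Schubert varieties are
\[X_{a,b}=\{\Lambda\subseteq\C^{a+2}\mid\Lambda\cap\C^{b+1}\ne0\},
\qquad a\ge b\ge0,\]
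and $\dim X_{a,b}=a+b$. Choosing a line $\ell\subseteq\Lambda\cap\C^{b+1}$
gives a resolution $Z_{a,b}$, which is a $\PP^a$-bundle over $\PP^b$. It is
small for $a>b$. For $a=b\ge1$ it is the blow-up of the Grassmannian
$X_{a,a}$ along $X_{a-1,a-1}$, which has codimension two. The form defined by
$g$ on this blow-up is $B_{a,a}(g)\oplus-B_{a-1,a-1}(g)$, the second term
being absent if $2a=k$. Hence $g\in\cU^k_2(m)$ if and only if $g$ defines a
standard form on $H^{2j}(Z_{a,b})$ whenever $a+b=k+2j$ and $j\le m$.

Put $x=c_1(\ell^*)$ and $y=c_1((\Lambda/\ell)^*)$. By the projective bundle
formula, $\int_{Z_{a,b}}f(x,y)$ is the coefficient of $x^by^{a+1}$ in
$(y-x)f$. In the basis $x^iy^{j-i}$, $0\le i\le\min(j,b)$, of
$H^{2j}(Z_{a,b})$, the form has matrix $(\beta_{b-i-i'})$. For $b\le j$ this
matrix is antitriangular with antidiagonal entries $\beta_0$. If $\beta_0>0$,
it stays nondegenerate along the segment from $g$ to $c^k$, so it is
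standard.

For $b=j+s$ with $0\le s\le k/2$, the matrix is
$H_{s,j}=(\beta_{s+j-i-i'})_{0\le i,i'\le j}$. It is standard when it is
nondegenerate of signature $\sum_{i\le j}(-1)^i$. In that case its
determinant has sign $(-1)^{j(j+1)/2}$. After reversing the rows, this says
that $\det(\beta_{s+i-i'})>0$. Conversely, for $s,j\ge1$, deleting the first
row and column of $H_{s,j}$ leaves $H_{s-1,j-1}$. So by induction on $j$ the
signs of the determinants determine the signatures. This proves the first
assertion.

For $g=c_1^2-tc_2$, write $g(z,1)=(1+\zeta z)(1+\zeta^{-1}z)$, where
$\zeta+\zeta^{-1}=2-t$. The determinants with $s=0$ equal $1$. By the
Jacobi--Trudi identity, those with $s=1$ are
\[d_j=h_{j+1}(-1,\zeta,\zeta^{-1})
=\sum_{i=0}^{j+1}(-1)^{j+1-i}h_i(\zeta,\zeta^{-1}),\]
where $h_i$ is the complete symmetric polynomial. We have $d_0=1-t$. For
$t\le0$ the numbers $h_i(\zeta,\zeta^{-1})$ are positive and strictly
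increasing, so all $d_j$ are positive. For $0<t<1$, write
$t=4\sin^2(\varphi/2)$ with $0<\varphi<\pi/3$. Then
$h_i(\zeta,\zeta^{-1})=\sin((i+1)\varphi)/\sin\varphi$, and summation gives
\[d_j\cos\tfrac\varphi2\,\sin\varphi=
\begin{cases}
\cos\frac{(j+3)\varphi}2\,\sin\frac{(j+2)\varphi}2&\text{for $j$ even},\\[2pt]
\sin\frac{(j+3)\varphi}2\,\cos\frac{(j+2)\varphi}2&\text{for $j$ odd}.
\end{cases}\]
Thus $d_0,\dots,d_m$ are positive if $\varphi<\pi/(2\lfloor m/2\rfloor+3)$.
Otherwise $\pi/(j+3)\le\varphi<\pi/(j+1)$ for some even $j\le m$, and then
$d_j\le0$. Every element of $\cU^2_2(m)$ has $\beta_0>0$, so it is a positive
multiple of some $c_1^2-tc_2$. Passing to the closure gives the stated bound.
\end{proof}

\end{document}
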